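\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\f}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{An Exponential Bound for $H$-Intersecting Families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $m(H)$ be the supremum of the densities of graph families in which every two members share a copy of $H$. Fixing one copy gives $m(H)\ge 2^{-e(H)}$. This is exact for large cliques, but for sparse bipartite graphs even the inequality $m(H)<1/2$ is very recent.

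We prove that $m(H)\le e^{-c\,\tw(H)}$ for every graph $H$, where $\tw$ denotes treewidth and $c>0$ is an absolute constant. The dependence on the treewidth is optimal up to the value of $c$. In particular, $m(H)=2^{-\Theta(e(H))}$ for all bounded-degree expanders, and hence for almost all cubic graphs.

The bound follows from a dimension-free concentration inequality: any two families of graphs, of densities $\alpha$ and $\beta$, have members whose symmetric difference has treewidth $O(\log(1/\alpha\beta))$.
\end{abstract}

\section{Introduction}

Let $\G_n$ be the set of graphs on $[n]=\{1,\ldots,n\}$, and let $\mu_p$ be the law of $G(n,p)$. A family $\f\subseteq\G_n$ is \emph{$H$-intersecting} if the common edges of every two of its members (not necessarily distinct) contain a copy of $H$. Put
\[
m(H)=\sup\{\mu_{1/2}(\f): n\ge 1,\ \f\subseteq \G_n \text{ is $H$-intersecting}\}.
\]
If $H$ has an edge, then $2^{-e(H)}\le m(H)\le 1/2$. The lower bound comes from the graphs that contain a fixed copy of $H$. The upper bound holds because $\f$ cannot contain both a graph and its complement.

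Keller and Lifshitz~\cite{KL} showed that above $p=1/2$ the constraint costs almost nothing.

\begin{theorem}[Keller and Lifshitz, 2016]\label{Thm:KL}
For every graph $H$ and every $p>1/2$, there are $H$-intersecting families $\f_n\subseteq\G_n$ with $\mu_p(\f_n)\to 1$.
\end{theorem}

By passing to up-closures, $m(H)$ bounds $\mu_p(\f)$ for all $p\le 1/2$. So $m(H)$ measures the jump at the threshold, and the basic problem is to understand how it depends on $H$.

\medskip

Much is known for cliques. Ellis, Filmus and Friedgut~\cite{EFF} proved the Simonovits--S\'os conjecture $m(K_3)=1/8$. The equality $m(K_t)=2^{-\binom t2}$ was obtained by Berger and Zhao~\cite{BZ} for $t=4$, by Mani and Zhang for $t=5$ (see~\cite{FH}), and by Fang and Huang~\cite{FH} for all large $t$. For general $H$, the entropy argument of Chung, Graham, Frankl and Shearer~\cite{CGFS} gives $m(H)\le 2^{1-\chi(H)}$; see Sason~\cite{Sas}.

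Sparse and bipartite graphs have been much harder. Alon observed that $m(H)=1/2$ for star forests, and conjectured that $m(H)$ is bounded away from $1/2$ for all other graphs (see~\cite{Ellis}). No non-trivial bound was known for any bipartite graph until Gillott~\cite{Gil} proved that $m(C_4)<1/2$ and that $m(K_{3,t})$ decays at least polynomially in $t$. He suggested that exponential decay is closer to the truth. Building on his method, Han and Wang proved Alon's conjecture (see~\cite{FH,KNST}), and Kupavskii, Noskov, Sokolov and Terekhov~\cite{KNST} obtained exponential decay in the analogous problem for arithmetic progressions. None of the bounds on $m(H)$ just quoted tends to zero along a sequence of graphs of bounded degree.

\medskip

We prove an exponential bound that applies to every graph.

\begin{theorem}\label{Main}
Let $\f\subseteq\G_n$, and suppose that $G_1\cap G_2$ has treewidth at least $t$ for all $G_1,G_2\in\f$. Then $\mu_p(\f)\le e^{-t/4100}$ for every $p\le 1/2$. In particular, every graph $H$ satisfies
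\[
m(H)\le e^{-\tw(H)/4100}.
\]
\end{theorem}

This determines $\log m(H)$ up to a constant factor whenever the treewidth of $H$ is proportional to its number of edges. Call $H$ an \emph{$\eta$-expander} if every set $U$ of at most half of its vertices has at least $\eta|U|$ neighbors outside $U$.

\begin{corollary}\label{Cor:Expanders}
We have $m(H)=2^{-\Theta(e(H))}$ in each of the following cases, with implied constants that depend only on the fixed parameters.
\begin{enumerate}
\item $H$ is an $\eta$-expander of maximum degree at most $\Delta$, for fixed $\eta>0$ and $\Delta$.
\item With high probability, $H$ is a random $\Delta$-regular graph, for fixed $\Delta\ge3$.
\item With high probability, $H\sim G(v,\lambda/v)$, for fixed $\lambda>1$.
\end{enumerate}
\end{corollary}

Thus Theorem~\ref{Main} is best possible up to the constant in the exponent, which we have not optimized. The treewidth cannot be replaced by the number of edges, even for regular graphs without leaves, as a variant of the pseudo-random construction of~\cite{KL} shows.

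\begin{proposition}\label{Prop:Hex}
If $H$ is a disjoint union of $t$ copies of $C_6$, then $m(H)\ge \exp(-O(t^{4/5}\log^2 t))$ as $t\to\infty$.
\end{proposition}

Theorem~\ref{Main} is a consequence of a statement about arbitrary pairs of families. Let $\tau(G)$ denote the vertex cover number of $G$. Consider a partition of the edges of $G$ into non-empty \emph{pieces}, and let $\ell(v)$ be the number of pieces that have an edge at $v$. The \emph{overlap} of the partition is $\sum_v\max\{\ell(v)-1,0\}$. Let $\sigma(G)$ be the least $k$ for which there is a partition of overlap at most $k$ in which every piece has vertex cover number at most $k$.

\begin{theorem}\label{Thm:Conc}
Let $P$ be a measure on $\G_n$ under which the edges appear independently, with arbitrary probabilities in $(0,1)$. For all non-empty $\A,\B\subseteq\G_n$, there exist $X\in\A$ and $Y\in\B$ with
\[
\sigma(X\triangle Y)\le 1025\,\ln\frac{1}{P(\A)P(\B)}.
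\]
\end{theorem}

We will see that $\tw(G)\le 2\sigma(G)$, and that the treedepth $\td(G)$ is at most $2\sigma(G)+1$. Hence, for every $\A\subseteq\G_n$ and every $t$,
\[
P(\A)\cdot P\big(\{Y:\ \tw(X\triangle Y)\ge t \text{ for all } X\in\A\}\big)\le e^{-t/2050}.
\]
Classical concentration of measure says that two families of constant measure have members that differ in $O(n)$ edges. Theorem~\ref{Thm:Conc} says that the differing edges can be made to form a graph of bounded treedepth. The inequality has the shape of Talagrand's convex distance inequality~\cite{Tal}, but it concerns a different kind of perturbation from those of~\cite{Gil,KNST}. There, coordinates are changed independently, with probabilities $p_e$ subject to a bound on $\sum p_e^2$. Already $p_e=2/n$ has $\sum p_e^2<2$ and typically produces a graph of treewidth $\Omega(n)$~\cite{LLO}.

\medskip

In the proof we build $X$ and $Y$ together, a few coordinates at a time, in the spirit of Marton's coupling argument~\cite{Mar}. Write $\kappa=\ln(1/P(\A)P(\B))$. In each round we select the $O(\kappa)$ vertices whose stars carry the most relative entropy, and we allow $X$ and $Y$ to differ only on edges that meet them. Every other vertex then either agrees on its edges to the selected vertices, or differs there and agrees on all its remaining edges. If its star has relative entropy $r$, the better option loses only $O(r^2)$ from a suitable potential, and the selected vertices pay for the sum of these losses. The exceptions to this rule increase the potential by a constant, so there are only $O(\kappa)$ of them. The potential is a non-linear version of the entropy functional that is dual to Brascamp--Lieb type inequalities (see Carlen and Cordero-Erausquin~\cite{CC}).

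\medskip

Theorem~\ref{Thm:Conc} also gives a bound for graphs of small treewidth, including trees.

\begin{corollary}\label{Cor:Connected}
Every connected graph $H$ satisfies $m(H)\le e^{-\sqrt{\tau(H)}/2900}$.
\end{corollary}

\noindent We do not expect this corollary to be sharp. If the overlap in Theorem~\ref{Thm:Conc} could be taken to be zero, it would improve to $e^{-\Omega(\tau(H))}$, which would be the right order for paths. We have not been able to prove this.

\section{Proof of Theorem~\ref{Thm:Conc}}
\label{sec:proof}

For a set $E$ of pairs of vertices, let $\Omega_E=\{0,1\}^E$, and let $E(v)$ be the set of pairs in $E$ that contain $v$. We write $P$ also for the marginal of $P$ on any $\Omega_E$, and all densities are taken with respect to $P$. For a distribution $\mu$ on $\Omega_E$ and for $Q\subseteq E$, let $\mu_Q$ be its marginal on $\Omega_Q$, and put
\[
D(\mu)=\sum_{x}\mu(x)\ln\frac{\mu(x)}{P(x)},\qquad D_Q(\mu)=D(\mu_Q),\qquad r_v(\mu)=D_{E(v)}(\mu).
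\]
For $z\in\Omega_Q$ and $\A\subseteq\Omega_E$, let $\A^z=\{y\in\Omega_{E\setminus Q}:(z,y)\in\A\}$. When $\mu_Q(z)>0$, let $\mu^z$ be the conditional distribution on $\Omega_{E\setminus Q}$ given $z$.

We need three standard facts about relative entropy. The second is Shearer's inequality~\cite{CGFS}.

\begin{proposition}\label{Prop:Entropy}
Let $\mu$ be a distribution on $\Omega_E$, and let $Q\subseteq E$.
\begin{enumerate}
\item[(a)] If $h:\Omega_E\to[-\infty,\infty)$ is not identically $-\infty$, then $\E_\mu h-D(\mu)\le\ln\E_Pe^h$, with equality exactly when $\mu$ is proportional to $e^hP$. In particular, $\E_\mu\ln\psi\le D(\mu)$ for every probability density $\psi$.
\item[(b)] If $Q_1,\ldots,Q_k\subseteq Q$ and each pair lies in at most $j$ of these sets, then $\sum_iD_{Q_i}(\mu)\le jD_Q(\mu)$.
\item[(c)] If $z\sim\mu_Q$, then $\E_zD(\mu^z)=D(\mu)-D_Q(\mu)$, and $\E_zD_R(\mu^z)\ge D_R(\mu)$ for every $R\subseteq E\setminus Q$.
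\end{enumerate}
\end{proposition}

\begin{proof}
In (a), the difference between the two sides is the relative entropy of $\mu$ with respect to the normalization of $e^hP$. Part (c) is the chain rule, together with the convexity of $D$. The same two facts show that for $e\notin R$, the increment $D_{R\cup\{e\}}(\mu)-D_R(\mu)$ is non-negative and non-decreasing in $R$. To obtain (b), order the pairs and write each of $D_{Q_i}(\mu)$ and $D_Q(\mu)$ as a sum of increments in that order.
\end{proof}

A \emph{reward system} is a sequence $\gamma=(\gamma_v)_{v\in[n]}$ of convex, non-decreasing, $\frac14$-Lipschitz functions on $[0,\infty)$ with $\gamma_v(0)=0$. For $\A\subseteq\Omega_E$, define
\[
J_\gamma(\mu)=\sum_v\gamma_v(r_v(\mu))-D(\mu),\qquad K_\gamma(\A)=\max\{J_\gamma(\mu):\mu(\A)=1\},
\]
with $K_\gamma(\emptyset)=-\infty$. For non-empty $\A$ the maximum exists by compactness, and we call a maximizer \emph{optimal}. Taking $P$ conditioned on $\A$ gives $K_\gamma(\A)\ge\ln P(\A)$. Each pair has two endpoints, so Proposition~\ref{Prop:Entropy}(b) gives, for every optimal $\mu$,
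\begin{equation}\label{Eq:Basic}
\sum_vr_v(\mu)\le 2D(\mu),\qquad\text{and hence}\qquad K_\gamma(\A)\le-\tfrac12D(\mu)\le0 .
\end{equation}

We first describe what happens to $K_\gamma$ when pairs at an unrewarded vertex are fixed.

\begin{lemma}\label{Lem:Pointwise}
Suppose that $\gamma_u\equiv0$ and $Q\subseteq E(u)$. Let $\mu$ be optimal for $\A$, let $\varphi$ be the density of $\mu_Q$, and let $\varphi_e$ be the density of $\mu_{\{e\}}$. There are numbers $t_e\in[0,\frac14]$, $e\in Q$, such that whenever $\varphi(z)>0$,
\[
K_\gamma(\A^z)\ge K_\gamma(\A)+\ln\varphi(z)-\sum_{e\in Q}t_e\ln\varphi_e(z_e).
\]
\end{lemma}

\begin{proof}
For each $v$, let $r\mapsto c_v+t_vr$ be a supporting line of $\gamma_v$ at $r_v(\mu)$, with $t_v\in[0,\frac14]$. For $v=u$ take $c_u=t_u=0$. Let $\psi_v$ be the density of $\mu_{E(v)}$. Define
\[
h(x)=\sum_v\big(c_v+t_v\ln\psi_v(x_{E(v)})\big)
\]
on the support of $\mu$, and $h=-\infty$ elsewhere. By Proposition~\ref{Prop:Entropy}(a), every distribution $\rho$ on this support satisfies $J_\gamma(\rho)\ge\E_\rho h-D(\rho)$, and equality holds for $\rho=\mu$. Taking $\rho$ proportional to $e^hP$, we get
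\[
K_\gamma(\A)=\E_\mu h-D(\mu)\le\ln\E_Pe^h\le J_\gamma(\rho)\le K_\gamma(\A).
\]
So equality holds throughout, and the density of $\mu$ is $e^{h-K_\gamma(\A)}$.

Now fix $z$ with $\varphi(z)>0$, and evaluate all functions with their $Q$-coordinates set to $z$. The density of $\mu^z$ is $e^{h-K_\gamma(\A)}/\varphi(z)$, whence
\begin{equation}\label{Eq:Dz}
D(\mu^z)=\E_{\mu^z}h-K_\gamma(\A)-\ln\varphi(z).
\end{equation}
Let $v\neq u$. If $uv\in Q$, then $\psi_v/\varphi_{uv}(z_{uv})$ is a probability density on $\Omega_{E(v)\setminus Q}$, so
\[
r_v(\mu^z)\ge\E_{\mu^z}\ln\psi_v-\ln\varphi_{uv}(z_{uv}).
\]
If $uv\notin Q$, the same holds without the last term. Put $t_{uv}=t_v$ for $uv\in Q$. The supporting lines now give
\[
\sum_v\gamma_v(r_v(\mu^z))\ge\E_{\mu^z}h-\sum_{e\in Q}t_e\ln\varphi_e(z_e).
\]
Subtracting~\eqref{Eq:Dz} gives the required lower bound on $J_\gamma(\mu^z)$, and $\mu^z$ is supported on $\A^z$.
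\end{proof}

\begin{lemma}\label{Lem:Expose}
Suppose that $\gamma_u\equiv0$, and let $\mu,\nu$ be optimal for the non-empty sets $\A,\B\subseteq\Omega_E$.
\begin{enumerate}
\item[(a)] For every $Q\subseteq E(u)$, we have $\sum_{z\in\Omega_Q}P(z)e^{2K_\gamma(\A^z)}\ge e^{2K_\gamma(\A)}$.
\item[(b)] If $r_u(\mu)+r_u(\nu)\le\frac12$, then some $w\in\Omega_{E(u)}$ satisfies
\[
K_\gamma(\A^w)+K_\gamma(\B^w)\ge K_\gamma(\A)+K_\gamma(\B)-3\big(r_u(\mu)+r_u(\nu)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the notation of Lemma~\ref{Lem:Pointwise}, parts (a) and (b) of Proposition~\ref{Prop:Entropy} show that every distribution $\rho$ on the support of $\varphi$ satisfies
\[
\sum_{e\in Q}t_e\,\E_\rho\ln\varphi_e\le\frac14\sum_{e\in Q}D_{\{e\}}(\rho)\le\frac14D(\rho).
\]
Therefore
\begin{equation}\label{Eq:Average}
\E_{z\sim\rho}K_\gamma(\A^z)-K_\gamma(\A)\ge\E_\rho\ln\varphi-\tfrac14D(\rho).
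\end{equation}

(a) For $\rho=\mu_Q$, the right-hand side of~\eqref{Eq:Average} is $\frac34D(\rho)$. By Proposition~\ref{Prop:Entropy}(a),
\[
\ln\sum_zP(z)e^{2(K_\gamma(\A^z)-K_\gamma(\A))}\ge\tfrac32D(\rho)-D(\rho)\ge0.
\]

(b) Take $Q=E(u)$, and let $\varphi,\varphi'$ be the densities of $\mu_Q,\nu_Q$. Write $r=r_u(\mu)$ and $s=r_u(\nu)$. Jensen's inequality gives $\E_P\sqrt\varphi=\E_\mu\varphi^{-1/2}\ge e^{-r/2}$. Thus, in the norm of $L^2(P)$, we have $\|\sqrt\varphi-1\|^2\le r$, and similarly $\|\sqrt{\varphi'}-1\|^2\le s$. It follows that
\[
\lambda:=\E_P\sqrt{\varphi\varphi'}=1-\tfrac12\big\|\sqrt\varphi-\sqrt{\varphi'}\big\|^2\ge1-r-s>0 .
\]
Let $\rho$ have density $\sqrt{\varphi\varphi'}/\lambda$, so that $\E_\rho\ln(\varphi\varphi')=2D(\rho)+2\ln\lambda$. Adding~\eqref{Eq:Average} for $\A$ and for $\B$, we obtain
\[
\E_{w\sim\rho}\big[K_\gamma(\A^w)+K_\gamma(\B^w)\big]-K_\gamma(\A)-K_\gamma(\B)\ge\tfrac32D(\rho)+2\ln\lambda\ge2\ln(1-r-s).
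\]
The last expression is at least $-3(r+s)$, since $r+s\le\frac12$.
\end{proof}

Fix $\eps=1/512$, and define
\[
q(r)=\begin{cases}32r^2,&0\le r\le\eps,\\ r/8-32\eps^2,&r\ge\eps.\end{cases}
\]
The second formula is the tangent to the first at $\eps$. So $q$ is convex, non-decreasing and $\frac18$-Lipschitz, and
\begin{equation}\label{Eq:q}
q(r)\le\min\{32r^2,\ r/8\}.
\end{equation}
The following trichotomy is the main step of the proof.

\begin{lemma}\label{Lem:Key}
Let $\A,\B\subseteq\Omega_E$ be non-empty, suppose that $\gamma_u\equiv0$, and let $Q\subseteq E(u)$. Let $\gamma'$ be obtained from $\gamma$ by changing $\gamma_u$ to $q$, and put $\Phi=K_\gamma(\A)+K_\gamma(\B)$. Then at least one of the following holds.
\begin{enumerate}
\item[(I)] There is $z\in\Omega_Q$ with $K_{\gamma'}(\A^z)+K_{\gamma'}(\B^z)\ge\Phi$.
\item[(II)] There are $z,z'\in\Omega_Q$ and $w\in\Omega_{E(u)\setminus Q}$ with $K_\gamma(\A^{(z,w)})+K_\gamma(\B^{(z',w)})\ge\Phi$.
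\item[(III)] There are $z,z'\in\Omega_Q$ with $K_{\gamma'}(\A^z)+K_{\gamma'}(\B^{z'})\ge\Phi+3\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\in\Omega_Q$, put
\[
a(z)=K_\gamma(\A^z)-K_\gamma(\A),\qquad b(z)=K_\gamma(\B^z)-K_\gamma(\B).
\]
If $\A^z\ne\emptyset$, choose a distribution $\pi_z$ that is optimal for $\A^z$ with respect to $\gamma$, and let $r(z)=\min\{\eps,r_u(\pi_z)\}$. Otherwise let $r(z)=0$. Define $s(z)$ from $\B^z$ in the same way. Evaluating $J_{\gamma'}$ at the chosen distributions gives
\begin{equation}\label{Eq:Reward}
K_{\gamma'}(\A^z)\ge K_\gamma(\A^z)+32r(z)^2,\qquad K_{\gamma'}(\B^z)\ge K_\gamma(\B^z)+32s(z)^2 .
\end{equation}

Suppose that (II) and (III) both fail. We claim that
\begin{equation}\label{Eq:Pairs}
a(z)+b(z')\le3r(z)+3s(z')\qquad\text{for all }z,z'\in\Omega_Q.
\end{equation}
This is trivial if $\A^z$ or $\B^{z'}$ is empty. If $r(z)=\eps$ or $s(z')=\eps$, it follows from~\eqref{Eq:Reward} and the failure of (III). In the remaining case neither $r(z)$ nor $s(z')$ is truncated, and their sum is less than $\frac12$. Lemma~\ref{Lem:Expose}(b), applied to $\A^z$ and $\B^{z'}$, then gives $w$ with
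\[
K_\gamma(\A^{(z,w)})+K_\gamma(\B^{(z',w)})\ge\Phi+a(z)+b(z')-3r(z)-3s(z'),
\]
and~\eqref{Eq:Pairs} follows from the failure of (II).

Let $M=\max_z(a(z)-3r(z))$, which is finite, and define
\[
f(z)=e^{2(a(z)-M)},\qquad g(z)=e^{2(b(z)+M)}.
\]
By the choice of $M$ and by~\eqref{Eq:Pairs}, we have $f(z)\le e^{6r(z)}$ and $g(z)\le e^{6s(z)}$ for all $z$. Lemma~\ref{Lem:Expose}(a) gives $\E_Pf\cdot\E_Pg\ge1$, so $\E_P(f+g)\ge2$. Fix $z$ with $f(z)+g(z)\ge2$, and put $\delta=\max\{r(z),s(z)\}\le\eps$.

Let $y$ be the larger of $f(z)$ and $g(z)$. Then $1\le y\le e^{6\delta}\le1+7\delta$, and so
\[
f(z)g(z)\ge y(2-y)=1-(y-1)^2\ge1-49\delta^2 .
\]
Consequently $a(z)+b(z)\ge\frac12\ln(1-49\delta^2)\ge-32\delta^2$. Together with~\eqref{Eq:Reward}, this gives~(I).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Conc}]
Put $\kappa=\ln(1/P(\A)P(\B))$. If the families meet, take $X=Y$. Otherwise $P(\A)P(\B)\le\frac14$, so $\kappa>1$, and $d:=\lceil1024\kappa\rceil\le1025\kappa$.

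We fix the coordinates of $X$ and $Y$ in steps, always on the same pairs for both graphs. At any time, $E$ denotes the set of pairs not yet fixed, and $\A,\B\subseteq\Omega_E$ denote the sections of the original families at the values given so far to $X$ and to $Y$, respectively. We also keep a reward system $\gamma$, a set $W$ of \emph{active} vertices, and a counter $L\ge0$. We maintain the inequality
\begin{equation}\label{Eq:Invariant}
K_\gamma(\A)+K_\gamma(\B)\ge-\kappa+3\eps L .
\end{equation}
It implies that both sections are non-empty. By~\eqref{Eq:Basic}, it also implies that
\begin{equation}\label{Eq:Consequences}
L\le\frac{\kappa}{3\eps}\le d\qquad\text{and}\qquad\sum_v\big(r_v(\mu)+r_v(\nu)\big)\le4\kappa
\end{equation}
whenever $\mu,\nu$ are optimal for $\A,\B$.

The steps are grouped in rounds. At the start of each round, $E$ consists of all pairs inside $W$, and $\gamma_v=q$ for every $v\in W$. Inactive vertices lie in no pair of $E$, so their rewards play no role. Initially $W=[n]$ and $L=0$, and~\eqref{Eq:Invariant} holds because $K_\gamma\ge\ln P$.

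If $|W|\le d$ at the start of a round, we put $S=W$, complete $X$ and $Y$ by arbitrary elements of the two sections, and stop. Otherwise the round has three stages.

\medskip\noindent\emph{Stage 1: selecting the centers.} Let $\mu,\nu$ be optimal for $\A,\B$, and put $R_v=r_v(\mu)+r_v(\nu)$. Let $S\subset W$ consist of $d$ vertices with the largest values of $R_v$, and let $\theta=\min_{v\in S}R_v$. Change the rewards to $\gamma_v(r)=r/4$ for $v\in S$, and to $\gamma_v\equiv0$ for $v\in W\setminus S$. By~\eqref{Eq:q} and~\eqref{Eq:Consequences}, this changes $J_\gamma(\mu)+J_\gamma(\nu)$ by at least
\[
\frac18\sum_{v\in S}R_v-32\sum_{v\in W\setminus S}R_v^2\ \ge\ \frac{d\theta}{8}-32\theta\cdot4\kappa\ \ge\ 0 .
\]
Hence~\eqref{Eq:Invariant} is preserved.

\medskip\noindent\emph{Stage 2: the other vertices.} Go through the vertices $u\in W\setminus S$ in any order. When $u$ is reached, we still have $\gamma_u\equiv0$, and no pair in $Q=\{uv:v\in S\}$ has been fixed. Apply Lemma~\ref{Lem:Key}, and act according to one of the alternatives that hold.
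\begin{itemize}
\item In case (I), set $X_Q=Y_Q=z$ and change $\gamma_u$ to $q$.
\item In case (II), set $X_Q=z$ and $Y_Q=z'$, give both graphs the value $w$ on $E(u)\setminus Q$, and remove $u$ from $W$.
\item In case (III), set $X_Q=z$ and $Y_Q=z'$, change $\gamma_u$ to $q$, and increase $L$ by one.
\end{itemize}
Each of these preserves~\eqref{Eq:Invariant}.

\medskip\noindent\emph{Stage 3: removing the centers.} Now no pair of $E$ joins $S$ to $W\setminus S$, and every vertex of $W\setminus S$ has reward $q$. Let $Q$ be the set of pairs inside $S$, let $\mu$ be optimal for the current $\A$, and let $z\sim\mu_Q$. Since $q$ is convex and non-decreasing, Proposition~\ref{Prop:Entropy}(c) gives
\[
\E_zJ_\gamma(\mu^z)\ge\sum_{v\in W\setminus S}q(r_v(\mu))-D(\mu)+D_Q(\mu)=K_\gamma(\A)+D_Q(\mu)-\frac14\sum_{v\in S}r_v(\mu).
\]
We have $E(v)\subseteq Q$ for all $v\in S$, so $\sum_{v\in S}r_v(\mu)\le2D_Q(\mu)$. Therefore some $z$ satisfies $K_\gamma(\A^z)\ge K_\gamma(\A)$. In the same way, some $z'$ satisfies $K_\gamma(\B^{z'})\ge K_\gamma(\B)$. Set $X_Q=z$ and $Y_Q=z'$, and remove $S$ from $W$. This preserves~\eqref{Eq:Invariant} and restores the conditions for the start of a round.

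\medskip

Every round shrinks $W$, so the process ends, with $X$ and $Y$ in the two original families. Partition the edges of $X\triangle Y$ according to the round in which they were fixed. Every edge of a piece meets the set $S$ of its round, so each piece has vertex cover number at most $d$.

A vertex $v$ can meet the piece of a given round only if it belongs to $S$ in that round, or if case (II) or (III) is applied to it in that round. The first two possibilities occur only in the last round in which $v$ is active. Hence $\ell(v)-1$ is at most the number of times that case (III) is applied to $v$. The overlap is therefore at most $L$, and $L\le d$ by~\eqref{Eq:Consequences}. We conclude that $\sigma(X\triangle Y)\le d\le1025\kappa$.
\end{proof}

\section{Proofs of the results on intersecting families}

The \emph{treedepth} $\td(G)$ is the least height, counted in vertices, of a rooted forest on $V(G)$ in which every edge of $G$ joins a vertex to one of its ancestors. The root-to-leaf paths of such a forest are the bags of a tree decomposition, so $\tw(G)\le\td(G)-1$.

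\begin{lemma}\label{Lem:Sigma}
Let $k=\sigma(G)$.
\begin{enumerate}
\item[(a)] Every subgraph $G'$ of $G$ has $\sigma(G')\le k$.
\item[(b)] There is a set $Z$ of at most $k$ vertices such that every component of $G-Z$ has vertex cover number at most $k$. Moreover, $\td(G)\le2k+1$ and $\tw(G)\le2k$.
\item[(c)] If $G$ is connected, then $\tau(G)\le k(k+1)\le2k^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a partition that attains $\sigma(G)$. Restricting it to $G'$ proves (a).

For (b), let $Z=\{v:\ell(v)\ge2\}$. Then $|Z|\le k$, and the edges of each component of $G-Z$ lie in a single piece. To bound the treedepth, arrange $Z$ in a path starting at the root. Below it, for each component of $G-Z$, hang a path formed by a minimum vertex cover of the component, and attach the other vertices of the component as leaves at the bottom. The height is at most $2k+1$.

For (c), we may assume that $G$ has an edge. Let $j$ be the number of pieces. The incidence graph between vertices and pieces is connected, so $\sum_v\ell(v)\ge|V(G)|+j-1$. Thus $j\le k+1$, and the union of minimum vertex covers of the pieces has size at most $k(k+1)$.
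\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main} and Corollary~\ref{Cor:Connected}]
Let $\f\subseteq\G_n$ be non-empty. Apply Theorem~\ref{Thm:Conc} with $P=\mu_{1/2}$, $\A=\f$ and $\B=\{\overline G:G\in\f\}$, where $\overline G$ is the complement of $G$. Since $G_1\cap G_2\subseteq G_1\triangle\overline{G_2}$, Lemma~\ref{Lem:Sigma}(a) shows that some $G_1,G_2\in\f$ satisfy
\begin{equation}\label{Eq:Intersection}
\sigma(G_1\cap G_2)\le2050\ln\frac1{\mu_{1/2}(\f)}.
\end{equation}
Under the hypothesis of Theorem~\ref{Main}, the left-hand side is at least $t/2$ by Lemma~\ref{Lem:Sigma}(b). This proves the theorem for $p=1/2$. For $p<1/2$, replace $\f$ by its up-closure, which satisfies the same hypothesis and whose $\mu_p$-measure is non-decreasing in $p$.

If $\f$ is $H$-intersecting, the left-hand side of~\eqref{Eq:Intersection} is at least $\sigma(H)$. Hence
\begin{equation}\label{Eq:mSigma}
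m(H)\le e^{-\sigma(H)/2050}.
\end{equation}
Corollary~\ref{Cor:Connected} follows from Lemma~\ref{Lem:Sigma}(c), as $2050\sqrt2<2900$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Expanders}]
Let $v$ be the number of vertices of $H$. We always have $m(H)\ge2^{-e(H)}$, and in all three cases $e(H)=O(v)$ (in the third, with high probability). By~\eqref{Eq:mSigma}, it suffices to show that $k=\sigma(H)$ is $\Omega(v)$.

In the first case, take $Z$ as in Lemma~\ref{Lem:Sigma}(b). Each component of $H-Z$ has at most $k(\Delta+1)$ vertices. If $k(\Delta+1)>v/4$, we are done. Otherwise, some union $U$ of these components has $v/4\le|U|\le v/2$. All the outside neighbors of $U$ lie in $Z$, so $k\ge\eta v/4$.

The second case reduces to the first. Indeed, Bollob\'as~\cite{Bol} proved that for fixed $\Delta\ge3$, the edge isoperimetric number of a random $\Delta$-regular graph is, with high probability, at least a positive constant $c_\Delta$. Such a graph is a $(c_\Delta/\Delta)$-expander.

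In the third case, Lee, Lee and Oum~\cite{LLO} proved that for fixed $\lambda>1$, the graph $G(v,\lambda/v)$ has treewidth $\Omega(v)$ with high probability. Now apply Lemma~\ref{Lem:Sigma}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Hex}]
By the Bondy--Simonovits theorem~\cite{BS}, there is a constant $C$ such that every graph with at most $n$ vertices and more than $Cn^{4/3}$ edges contains $C_6$. Let $n=\lceil t^{6/5}\rceil$, and let $\f$ consist of all $G\in\G_n$ such that
\[
e(G-U)>\frac12\binom{n-|U|}{2}+Cn^{4/3}\qquad\text{whenever }|U|\le6t.
\]
For $G_1,G_2\in\f$, the graph $G_1\cap G_2$ has more than $Cn^{4/3}$ edges after the deletion of any set of at most $6t$ vertices. So we can find $t$ disjoint copies of $C_6$ in it greedily.

Let $\delta=n^{-2/3}\ln n$, $p=\frac12+\delta$ and $G\sim G(n,p)$. Call $|G\cap Q|-|Q|/2$ the \emph{surplus} of a set $Q$ of pairs. With probability $1-o(1)$, the set of all pairs has surplus at least $\frac15n^{4/3}\ln n$. For $|U|\le6t$, at most $6tn$ pairs meet $U$. By Hoeffding's inequality, their surplus exceeds
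\[
6\delta tn+6t\sqrt{n\ln n}=O\big(n^{4/3}\sqrt{\ln n}\big)
\]
with probability at most $n^{-12t}$. There are at most $(n+1)^{6t}$ sets $U$, so $\mu_p(\f)=1-o(1)$. Finally, the Cauchy--Schwarz inequality gives
\[
\mu_p(\f)^2\le\mu_{1/2}(\f)\,(1+4\delta^2)^{\binom n2}.
\]
Hence $\mu_{1/2}(\f)\ge\exp(-O(n^{2/3}\ln^2n))=\exp(-O(t^{4/5}\log^2t))$.
\end{proof}

\end{document}
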